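\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\COMP}{\mathrm{COMP}}
\newenvironment{proof}{\par\noindent{\em Proof.} }{ $\Box$\par\medskip}
\begin{document}
\title{The equality problem for infinite words generated by arbitrary
morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the equality of two pure morphic words is decidable in polynomial
time, with no assumption on the morphisms. For recurrent words over $n$
letters, and hence for primitive morphisms, we give a test which uses $O(n)$
iterations and no balance condition. We also obtain a linear bound for the D0L
sequence equivalence problem.
\end{abstract}

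\section{Introduction}
Culik II and Harju \cite{CH} proved that the equality of two pure morphic words
is decidable, and Honkala \cite{H1} gave a second proof; see also \cite{H4}.
For primitive morphisms $g,h$ on $n$ letters, Honkala \cite{H3} showed that
$g^\omega(x)=h^\omega(x)$ holds exactly when $g^{2n-2}h^{2n-2}$ and
$h^{2n-2}g^{2n-2}$ satisfy a balance condition and pass a comparability test
after $\lfloor 9n^3\sqrt{n\log n}\rfloor$ iterations. Durand \cite{D} treated
the primitive case by return words, with much larger bounds.

The related sequence equivalence problem asks whether $g^i(y)=h^i(y)$ for all
$i$. The $2n$-conjecture says that $2n$ terms suffice to decide this. It is
known that $2n+1$ terms suffice for marked morphisms \cite{H5} and
$7n^3\sqrt{n\log n}$ terms for smooth loop-free morphisms \cite{H2}, and that
the problem is in P for each fixed alphabet \cite{R2}. To our knowledge, no
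polynomial bound and no polynomial time algorithm was known for either problem
in general.

Our aim is to remove the primitivity and balance conditions from the theorem of
\cite{H3} and to lower its bound. Let $g$ and $h$ be any morphisms of an
$n$-letter alphabet, possibly erasing. We define a function $B(n)=O(n)$ and
prove the following.
\begin{itemize}
\item If $g^i(y)=h^i(y)$ for $i\le B(n)$, then this holds for all $i$
(Theorem \ref{seq}). This is the $2n$-conjecture up to a constant factor.
\item Suppose that $g^\omega(x)$ and $h^\omega(x)$ exist and that $px$ is a
prefix of $g^\omega(x)$ with $p$ nonempty. Such a $p$ always exists if $g$ is
primitive. Then $g^\omega(x)=h^\omega(x)$ if and only if $gh$ and $hg$ agree on
$(gh)^i(p)$ for $n\le i<n+B(n)$ (Theorem \ref{rec}). This test applies $g$ and
$h$ only $O(n)$ times in succession, against about $n^{4.5}\sqrt{\log n}$ times
in \cite{H3}. The linear order is optimal.
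\item Whenever $g^\omega(x)$ and $h^\omega(x)$ exist, they are equal if and
only if one of $g(gh)^A(x)$ and $h(gh)^A(x)$ is a prefix of the other. Here
$A=O(n^{10}\log M)$ and $M$ is the largest length of the image of a letter
(Theorem \ref{main}).
\end{itemize}
Consequently both problems are in P. We have not obtained a bound independent
of $M$ when $x$ occurs only once in $g^\omega(x)$, nor the constant $2$ of the
$2n$-conjecture.

Several ingredients come from earlier work. The comparison of $gh$ with $hg$
and the passage to a primitive part of the alphabet go back to \cite{CH}. We
encode words by their Fox derivatives \cite{F}; encodings of this kind were
applied to D0L systems by Ruohonen \cite{R1,R2} and to word equations by
Saarela \cite{Sa}. Stabilizing chains of fields attached to a recursive
sequence appear in \cite{CDMP}.

Section 2 contains the preliminaries. Section 3 deals with D0L sequences and
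Section 4 with recurrent words. In Section 5 we derive a balance property from
the existence of a long common prefix, and in Section 6 we use it to settle the
general case. For background on morphisms and periods see \cite{L,RS}.

\section{Preliminaries}
\subsection{Basic definitions}
Throughout, $X$ is an alphabet with $n$ letters. We write $u\preceq v$ if $u$
is a prefix of $v$, and call two words {\em comparable} if one is a prefix of
the other. The set of words $y$ such that $g(y)$ and $h(y)$ are comparable is
$\COMP(g,h)$. The Parikh vector of $y$ is $[y]$, and $|y|_Z$ counts the
occurrences in $y$ of letters of $Z$. For a morphism $g$ we put
$M_g=\max_a|g(a)|$ and define the matrix $T_g$ by $[g(y)]=T_g[y]$. The word
$g^\omega(x)=\lim g^i(x)$ {\em exists} if $x\preceq g(x)$ and
$|g^i(x)|\to\infty$. Logarithms are to base $2$.

Let $z$ be a primitive word. A word is {\em $z$-periodic} if it is a factor of
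$z^\omega$. All occurrences in $z^\omega$ of a given word of length at least
$|z|$ are congruent modulo $|z|$. This fact and the theorem of Fine and Wilf
give the following lemma.

\begin{lemma}\label{per}
\begin{enumerate}
\item[(i)] If $y_1y_2$ and $y_2y_3$ are $z$-periodic and $|y_2|\ge|z|$, then
$y_1y_2y_3$ is $z$-periodic.
\item[(ii)] If $y$ has period $\pi$ and has a $z$-periodic factor of length at
least $\pi+|z|$, then $|z|$ divides $\pi$ and $y$ is $z$-periodic.
\end{enumerate}
\end{lemma}

\subsection{Products of two morphisms}
Assume that $g^\omega(x)$ and $h^\omega(x)$ exist. A {\em product} is a word
over $\{g,h\}$. It acts by composition, the leftmost factor being applied last.
Products are {\em distinct} if they differ as words. Let $w$ be the longest
common prefix of $g^\omega(x)$ and $h^\omega(x)$, and put
$$w_t=(gh)^t(x).$$
If $w$ is finite, let $b_g\ne b_h$ be the letters following it in the two
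infinite words. The next lemma is a variant of \cite[Lemma 5]{H3}.

\begin{lemma}\label{prod}
Let $f$ be a nonempty product and let $q$ be a nonempty finite prefix of $w$.
\begin{enumerate}
\item[(i)] The word $f(q)$ is comparable with $w$ and has $q$ as a proper
prefix.
\item[(ii)] If $w$ is finite, then $w\preceq f^i(x)$ for all large $i$, and
$f(w)$ begins with $wb_g$ or $wb_h$ according as $f$ begins with $g$ or $h$.
\item[(iii)] If $f$ has length at most $s$ and $w_{s+t}\preceq w$, then
$f(w_t)\preceq w_{s+t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The word $g(q)$ is a prefix of $g^\omega(x)$. It is longer than $q$, since
otherwise $g^i(x)\preceq q$ for all $i$. In particular $wb_g\preceq g(w)$ if
$w$ is finite. The same holds for $h$, and (i) and (ii) follow by induction. It
also follows that, if a product maps $x$ to a prefix of $w$, then deleting one
of its factors replaces the image of $x$ by a prefix of that image. As
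$f(gh)^t$ arises from $(gh)^{s+t}$ by deletions, we get (iii).
\end{proof}

\subsection{Finite groups of rational matrices}
For a finite group $G$ let $l(G)$ be the largest number of strict inclusions in
a chain of subgroups. Let $\ell(n)$ be the maximum of $l(G)$ over the finite
subgroups of $GL_n(\Q)$, and define
$$B(n)=3n+\ell(n).$$
By Minkowski's theorem \cite[Theorem 5.1]{Se}, the exponent of a prime $p$ in
the order of such a subgroup is at most
$\sum_{i\ge0}\lfloor n/(p^i(p-1))\rfloor$. The sum of these numbers over all
$p$ is an explicit upper bound for $\ell(n)$, of order $n\log\log n$. The next
lemma uses the classification of finite simple groups. Its only role is to
remove the factor $\log\log n$.

\begin{lemma}\label{chain}
$\ell(n)=O(n)$.
\end{lemma}
\begin{proof}
The function $l$ is monotone, is additive on extensions, and satisfies
$l(G)\le\log|G|$. Also $l(\mathrm{Sym}(k))\le 2k-2$ by \cite{B}. We prove
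$l(G)\le Cn-2$ by induction on $n$. If $G$ is reducible over $\Q$, it embeds in
the direct product of two groups of smaller degree, and the bound follows. If
$G$ is imprimitive, it embeds in $H\wr\mathrm{Sym}(k)$ with $H$ of degree
$n/k$, and $l(G)\le k(Cn/k-2)+2k-2$. It remains to show that $l(G)=O(n)$ for
primitive $G$.

By Clifford's theorem each normal subgroup of $G$ then acts homogeneously, so
it has a faithful irreducible complex representation of degree at most $n$. Let
$A$ be a maximal abelian normal subgroup. It is cyclic and
$\varphi(|A|)\le n$. Hence $|A|\le2n^2$, and $H=C_G(A)$ has index at most $n$.
Let $F$ be the Fitting subgroup of $H$. By the maximality of $A$, every
characteristic abelian subgroup of $F$ lies in $A$. Thus $F$ has centre $A$ and
class at most two. So $|F:A|$ is the square of the degree of a faithful
irreducible representation, and $|F|\le 2n^4$.

Let $E$ be the product of the components of $H$, with simple quotients
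$S_1,\dots,S_k$. A faithful irreducible representation of $E$ is a tensor
product. Hence the $S_i$ have nontrivial projective representations of degrees
$d_i\ge2$ with $\prod d_i\le n$. In particular $k\le\log n$ and
$\sum d_i\le n$. We have $C_H(FE)\le F$, the group $\Aut E$ embeds in
$\Aut(\prod S_i)$, and $\log|\Aut F|\le\log^2|F|$. Therefore
$$l(G)\le O(\log^2 2n)+\sum_i l(\Aut S_i).$$
With finitely many exceptions, $S_i$ is alternating of degree at most $d_i+1$,
or is of Lie type and satisfies $\log|\Aut S_i|=O(\log^2d_i)$ by the bounds of
Landazuri and Seitz; see \cite[Section 5.3]{KL}. In all cases
$l(\Aut S_i)=O(d_i)$.
\end{proof}

\section{The equality problem for D0L sequences}
For a subgroup $L$ of $\Q^n$ let $\Q[L]$ be its group algebra over $\Q$, with
basis $t^v$ ($v\in L$), and let $\Q(L)$ be its field of fractions. Put
$R=\Q[\Z^n]$. For $y$ in the free group on $X$ define the row vector
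$D(y)\in R^n$ by letting $D(a)$ be the unit vector of the letter $a$ and
$$D(yy')=D(y)+t^{[y]}D(y').$$
If $y\in X^*$, the $a$-coordinate of $D(y)$ is the sum of the $t^{[q]}$ with
$qa\preceq y$. Hence $D$ is injective on $X^*$. An endomorphism $\phi$ of the
free group satisfies
$$D(\phi(y))=\sigma(D(y))J,$$
where $\sigma$ is the ring endomorphism $t^v\mapsto t^{T_\phi v}$ and the rows
of $J$ are the vectors $D(\phi(a))$.

Let $\gamma=(\gamma_0,\dots,\gamma_{r-1})\in\Q(L)^r$ with $L$ finitely
generated. The ring $\Q[L]$ is factorial. So we can write $\gamma_j=c_j/c_r$,
where $c_0,\dots,c_r\in\Q[L]$ have no common prime factor. This {\em reduced
form} is unique up to a common monomial factor. It stays reduced when $L$ is
enlarged: the larger ring is free over the smaller one, so a prime of height
one contracts to a prime of height at most one. Hence the finite set
$E(\gamma)$ of differences of exponents occurring in $c_0,\dots,c_r$ depends
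only on $\gamma$. Its span $\Lambda(\gamma)$ is the smallest subspace $P$ of
$\Q^n$ with $\gamma\in\Q(P)^r$. For any subspace $P$ with $\gamma\in\Q(P)^r$,
the group $GL(P)$ acts on $\Q(P)$, and $E(\theta\gamma)=\theta E(\gamma)$ for
$\theta\in GL(P)$.

\begin{lemma}\label{fox}
Let $\phi$ and $\psi$ be endomorphisms of the free group on $X$ and let
$y_i=\phi^i(y_0)$. If $\psi(y_i)=y_{i+1}$ for $0\le i<B(n)$, then
$D(\psi(y_i))=D(y_{i+1})$ for all $i\ge0$.
\end{lemma}
\begin{proof}
Let $\sigma,J$ belong to $\phi$ and let $\tau,J'$ belong to $\psi$. Put
$d_i=D(y_i)$, so that $d_{i+1}=\sigma(d_i)J$. We know that
\begin{equation}\label{goal}
d_{i+1}=\tau(d_i)J'
\end{equation}
for $i<B(n)$, and we have to prove this for all $i$.

First we find a recurrence for the $d_i$. The matrix $T_\phi$ is bijective on
$V=T_\phi^n\Q^n$, so $\sigma$ induces an automorphism of $\Q(V)$. The vectors
$d_i'=\sigma^n(d_i)$ lie in $\Q(V)^n$ and satisfy
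$$d'_{i+1}=\sigma(d'_i)\sigma^n(J),\qquad d_{n+i}=d'_iJ_n,$$
where $J_n$ is the matrix belonging to $\phi^n$. Let $m\le n$ be least such
that $d'_m$ is a linear combination of its predecessors. If $d'_m=0$, then
$d_i=0$ for $i\ge 2n$ and we are done. Otherwise write
$d'_m=\sum_{j<r}\gamma_jd'_{m-r+j}$ with $\gamma\in\Q(V)^r$ and
$\gamma_0\neq0$. Put $\gamma^{(k)}=\sigma^k(\gamma)$. Shifting the indices by
$k$ replaces $\gamma$ by $\gamma^{(k)}$ in this relation. As
$\gamma_0^{(k)}\ne0$, any $r$ consecutive vectors $d'_i$ with $i\ge m-r$ span
the same space, and so they are independent. With $b=n+m-r$ we obtain
\begin{equation}\label{recur}
d_{b+k+r}=\sum_{j<r}\gamma^{(k)}_jd_{b+k+j}\qquad(k\ge0),
\end{equation}
and $b+r\le 2n$. The vectors on the right are independent because their images
under $\sigma^n$ are. Thus (\ref{recur}) determines $\gamma^{(k)}$, and the
entries of $\gamma^{(k)}$ lie in $\Q(\Z^n)$. Put
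$\Lambda_k=\Lambda(\gamma^{(k)})=T_\phi^k\Lambda_0\subseteq V$. Choose a
reduced form $c_0,\dots,c_r\in R$ of $\gamma^{(k)}$ with exponents in
$\Lambda_k$.

Next we claim that
\begin{equation}\label{tau}
\tau(c_r)\neq0\quad\mbox{and}\quad\gamma_j^{(k+1)}=\tau(c_j)/\tau(c_r)
\quad(j<r)
\end{equation}
if $b+k+r<B(n)$. By (\ref{goal}), the map $d\mapsto\tau(d)J'$ sends
$d_{b+k},\dots,d_{b+k+r-1}$ to independent vectors. So these vectors have an
$r\times r$ minor $\Delta$ with $\tau(\Delta)\ne0$. Cramer's rule gives
$\Delta\gamma_j^{(k)}\in R$ for all $j$. Hence $c_r$ divides $\Delta$, and
$\tau(c_r)\neq0$. Now multiply (\ref{recur}) by $c_r$ and apply the same map.
The uniqueness of $\gamma^{(k+1)}$ gives (\ref{tau}).

In particular $\Lambda_{k+1}\subseteq T_\psi\Lambda_k$ for $k<n$. Equality
holds because all the $\Lambda_k$ have the same dimension. Let
$P=\Lambda_0+\dots+\Lambda_{n-1}$. By the Cayley--Hamilton theorem $P$ is
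invariant under $T_\phi$, and so $T_\psi P=T_\phi P=P$. Let
$\theta,\theta'\in GL(P)$ be the restrictions of $T_\phi$ and $T_\psi$. We have
$\theta\gamma^{(k)}=\gamma^{(k+1)}$ for all $k$, and by (\ref{tau})
\begin{equation}\label{theta}
\theta'\gamma^{(k)}=\gamma^{(k+1)}
\end{equation}
for $k<n+\ell(n)$.

Let $\Gamma_j$ be the subgroup of $GL(P)$ fixing each of
$\gamma^{(0)},\dots,\gamma^{(j)}$. The group $\Gamma_{n-1}$ is finite, since it
permutes the finite spanning set $\bigcup_{k<n}E(\gamma^{(k)})$ of $P$.
Therefore $\Gamma_j=\Gamma_{j+1}$ for some $j$ with $n-1\le j<n+\ell(n)$. Then
$\Gamma_j\subseteq\theta\Gamma_j\theta^{-1}$, and equality holds by finiteness.
Consequently $\Gamma_j$ fixes every $\gamma^{(k)}$. Since
$\theta^{-1}\theta'\in\Gamma_j$, equation (\ref{theta}) holds for all $k$.

As $\tau$ acts on $R\cap\Q[P]$ by $\theta'$, also (\ref{tau}) holds for all
$k$. Assume now that (\ref{goal}) holds for $i<b+k+r$. Multiply (\ref{recur})
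by $c_r$, apply $d\mapsto\tau(d)J'$ and divide by $\tau(c_r)$. This gives
(\ref{goal}) for $i=b+k+r$, and the lemma follows by induction.
\end{proof}

Since $D$ is injective on $X^*$, we obtain our first result.

\begin{theorem}\label{seq}
Let $g,h:X^*\longrightarrow X^*$ be morphisms and let $y\in X^*$. If
$g^i(y)=h^i(y)$ for $0\le i\le B(n)$, then $g^i(y)=h^i(y)$ for all $i\ge0$.
\end{theorem}

\section{The equality problem for recurrent words}
The word $g^\omega(x)$ is recurrent exactly when it has a prefix $px$ with $p$
nonempty. The shortest such $px$ is then a prefix of $g^n(x)$. In this section
$f_1=gh$ and $f_2=hg$.

\begin{lemma}\label{comm}
Assume that $g^\omega(x)=h^\omega(x)=w$ and $px\preceq w$ with $p$ nonempty.
Then $f_1f_1^i(p)=f_2f_1^i(p)$ for all $i\ge n$.
\end{lemma}
\begin{proof}
Both words are prefixes of $w$, and the difference of their lengths is a linear
function of $T_{f_1}^i[p]$. Since $T_{f_1}$ is bijective on $T_{f_1}^n\Q^n$, it
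suffices to treat large $i$. The constants in this proof depend on $g$, $h$
and $p$.

We may assume that all letters occur in $w$. Let $Z$ be the set of letters $a$
such that $x$ occurs in $f(a)$ for some product $f$. Images of letters outside
$Z$ contain no letters of $Z$. Hence erasing the letters outside $Z$ gives two
morphisms of $Z^*$ which again satisfy the hypothesis. Our two prefixes are
both followed by $x$, so they are equal if they contain equally many letters of
$Z$. Thus we may assume that $X=Z$.

We show that $w$ has letter frequencies. Let $Z_0$ consist of the letters $a$
such that $x$ occurs in $f_1^j(a)$ for some $j$. The matrix $T_{f_1}$ is block
triangular and its block on $Z_0$ is primitive. If $\rho$ is the Perron root of
this block, then $|w_i|_b$ has exact order $\rho^i$ for $b\in Z_0$. If $x$
occurs in $f(a)$ and $f$ has length $s$, then
$|w_i|_a\le|f(w_i)|_x\le|w_{i+s}|_x$ by Lemma \ref{prod}. So
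$|w_i|=O(\rho^i)$, and there is $c>0$ such that $|q|_x\ge c|q|$ for all
prefixes $q$ of $w$.

The other diagonal block has spectral radius less than $\rho$. Otherwise, for
some $b\in Z_0$, the word $f_1(b)$ would contain a letter $a\notin Z_0$ with
$|f_1^j(a)|$ of order at least $\rho^j$. Then
$|w_i|\ge\sum_{j<i}|w_{i-1-j}|_b\,|f_1^j(a)|$ would be of order at least
$i\rho^i$. It follows that $\rho^{-j}T_{f_1}^j$ tends to $\nu\xi$, where $\nu$
is a nonnegative column vector with sum $1$ and $\xi$ is a nonnegative row
vector with $\xi_x>0$. For fixed $j$, each prefix of $w$ consists of a word
$f_1^j(q)$ with $q\preceq w$ and a suffix of bounded length. Moreover
$\xi[q]\ge c\xi_x|q|$. Taking $j$ large, we see that $[q]/|q|\to\nu$ along the
prefixes $q$ of $w$. As $g$ and $h$ map prefixes to longer prefixes, $\nu$ is
an eigenvector of both $T_g$ and $T_h$. Hence
$$|f_1(q)|-|f_2(q)|=o(|q|).$$

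Now take $q=f_1^i(p)$ and let $d$ be the absolute value of this difference. We
have $|q|=O(|w_i|)$, and each of $q$, $f_1(q)$ and $f_2(q)$ is followed in $w$
by $w_i$. Suppose that $d\ne0$ and that $i$ is large. Then $w_i$ has period
$d=o(|w_i|)$. Let $z$ be the primitive root of its prefix of length $d$. The
words $g(zz)$ and $h(zz)$ are prefixes of $w_i$, so $g(z),h(z)\in z^+$ by Lemma
\ref{per}(ii). Thus $w=z^\omega$ and $f_1(z)=f_2(z)$. Since $qz\preceq w$, we
have $q\in z^*$. This gives $d=0$, a contradiction.
\end{proof}

\begin{theorem}\label{rec}
Let $g,h:X^*\longrightarrow X^*$ be morphisms such that $g^\omega(x)$ and
$h^\omega(x)$ exist. Let $px\preceq g^\omega(x)$ with $p$ nonempty. Then
$g^\omega(x)=h^\omega(x)$ if and only if
\begin{equation}\label{test}
f_1f_1^i(p)=f_2f_1^i(p)\qquad\mbox{for } n\le i<n+B(n).
\end{equation}
\end{theorem}
\begin{proof}
Necessity is Lemma \ref{comm}. Conversely, by Lemma \ref{fox} the equations
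(\ref{test}) extend to all $i\ge n$. If $w$ were finite, then by Lemma
\ref{prod}(ii) their two sides would begin with $wb_g$ and $wb_h$ for large
$i$.
\end{proof}

A linear number of iterations is necessary, even for primitive morphisms. Let
$X=\{a_1,\dots,a_n\}$ and $x=a_1$. Put $g(a_i)=h(a_i)=a_1a_{i+1}$ for $i<n$,
$g(a_n)=a_1a_1$ and $h(a_n)=a_1a_2$. For each $k<n$, all products of length $k$
agree on $x$. But $g^n(x)$ and $h^n(x)$ are different words of equal length, so
$g^\omega(x)\ne h^\omega(x)$. With $p=a_1a_2$, the equation in (\ref{test})
holds for all $i\le(n-4)/2$.

\section{Balance properties of morphisms}
From now on $B=B(n+1)$. We first record that two different overlaps of the same
pair of words force a period.

\begin{lemma}\label{overlap}
Let $\phi,\psi$ be morphisms and put $\beta(q)=|\phi(q)|-|\psi(q)|$. Assume
that $qy,q'y\in\COMP(\phi,\psi)$, that $\beta(q)\ne\beta(q')$, and that
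$|\beta(q)|,|\beta(q')|\le\Delta$. Take the prefix of $\phi(y)$ of length
$\min(|\phi(y)|,|\psi(y)|)$ and delete $\lfloor\Delta\rfloor$ letters at each
end. The remaining word has period $|\beta(q)-\beta(q')|$.
\end{lemma}
\begin{proof}
For each remaining position $i$, the $i$th letter of $\phi(y)$ equals the
letters of $\psi(y)$ in positions $i+\beta(q)$ and $i+\beta(q')$.
\end{proof}

The next lemma concerns morphisms $g,h$ of $(Z\cup\{\#\})^*$, where
$1\le|Z|\le n$, with the following properties.
\begin{enumerate}
\item[(a)] $g(\#),h(\#)\in\#Z^+$.
\item[(b)] For $a\in Z$, both $g(a)$ and $h(a)$ lie in $Z^*$ and contain every
letter of $Z$.
\item[(c)] $M_g,M_h\le K$, where $K\ge2^n$.
\end{enumerate}
We use the notation of Section 2.2 with $x=\#$. Put
$$S=\lceil C_0n\log K\rceil,\qquad N=(B+2)S,$$
where $C_0$ is a sufficiently large absolute constant.

\begin{lemma}\label{bal}
Assume (a)--(c) and $w_N\preceq w$. Then there are distinct products
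$\phi,\psi$ of equal length at most $S$, a letter $b\in Z$, a prefix $\alpha b$
of $\phi(b)$, and a prefix $q_0b$ of $w_S$ with the following property. If
$q_{i+1}=\phi(q_i)\alpha$, then $|\phi(q_i)|-|\psi(q_i)|$ has the same value
$c$ for $0\le i\le B$, and $|c|<\min(|\phi(b)|,|\psi(b)|)$.
\end{lemma}
\begin{proof}
Put $\kappa=gh$. Suppose first that $Z=\{b\}$. Take $j=\lceil2\log K\rceil$,
$\phi=gh\kappa^j$, $\psi=hg\kappa^j$, $q_0=\#$ and $\alpha$ empty. Since
$|gh(b)|=|hg(b)|$, the difference of lengths is always
$c=|gh(\#)|-|hg(\#)|$. If $\kappa(b)=b$, then $c=0$. Otherwise
$|c|<K^2\le|\phi(b)|=|\psi(b)|$.

Let then $|Z|\ge2$, and put $m(f)=\min_{a\in Z}|f(a)|$. If $f=f'g$ or $f=f'h$,
then (b) and (c) give
$$\sum_{b\in Z}|f'(b)|\le|f(a)|\le K\max_{b\in Z}|f'(b)|\qquad(a\in Z).$$
It follows, by induction in the case of $\#$, that
\begin{equation}\label{sizes}
m(f)\ge2m(f'),\qquad |f(a)|\le Km(f)\quad(a\in Z),\qquad |f(\#)|\le2Km(f).
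\end{equation}

Put $\eta=1/(32(n+1)K^5)$. There are $2^s$ products of length $s$, and the
lengths of their images of letters lie in $[1,K^s]$. Cover this range by
$sK^{O(1)}$ intervals with ratio $1+\eta/(2K)$. For a suitable $s=O(n\log K)$
we have $2^s>(sK^{O(1)})^{n+1}$. Hence there are distinct products $f,f^*$ of
length $s$ such that $|f(a)|$ and $|f^*(a)|$ lie in the same interval for every
letter $a$, including $\#$. With $m=m(f)$, (\ref{sizes}) gives
\begin{equation}\label{close}
\bigl||f(a)|-|f^*(a)|\bigr|\le\eta m\qquad(a\in Z\cup\{\#\}).
\end{equation}
We distinguish two cases according to whether the following holds.
\begin{enumerate}
\item[(P)] For some primitive word $z$ with $|z|\le m$, the word $w$ has a
$z$-periodic factor $y\in Z^*$ with $|y|\ge8K^5|z|$.
\end{enumerate}

{\em Case 1: (P) fails.} Take $\phi=f$ and $\psi=f^*$, and put
$\beta(q)=|\phi(q)|-|\psi(q)|$ and $\Delta=(n+1)\eta m$. We claim that, for
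prefixes $qa$ of $w_{N-s}$, the value $\beta(q)$ depends only on the letter
$a$. All these prefixes are in $\COMP(\phi,\psi)$ by Lemma \ref{prod}(iii).
Suppose that $qa$ is the shortest one whose value differs from that of an
earlier prefix $q'a$. Up to this point new values arise only at first
occurrences of letters, and by (\ref{close}) each is within $\eta m$ of an
earlier value. So $|\beta(q)|,|\beta(q')|\le\Delta$. By Lemma \ref{overlap},
$\phi(a)$ has a factor of length at least $m/2$ with a period at most
$2\Delta=m/(16K^5)$. This gives (P), and the claim is proved.

The same count shows that all the values satisfy $|\beta(q)|\le\Delta$. We can
therefore take $q_0=\#$, the second letter $b$ of $w$, and any prefix
$\alpha b$ of $\phi(b)$.

{\em Case 2: (P) holds.} Let $i$ be least with $m(g^i)\ge2|z|$. By
(\ref{sizes}), $m(g^{i+2})\le K^4m(g^{i-1})$, so all images of letters under
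$g^{i+2}$ are shorter than $4K^5|z|$. As $g^\omega(\#)$ is a concatenation of
such images, $y$ contains $g^{i+2}(a)$ for some $a\in Z$. Hence it contains
$g^i(a)$, $g^{i+1}(a)$ and all letters of $Z$. The word $g^i(a)$ begins with
$z'z'$ for a conjugate $z'$ of $z$, and $g(z'z')$ is $z$-periodic. By Lemma
\ref{per}(ii), $g(z')$ is a power of a conjugate of $z$. The same argument
applies to $h$. Thus $g$ and $h$ preserve $z$-periodicity, every product maps
each letter of $Z$ to a $z$-periodic word, and $|gh(z)|=|hg(z)|$.

In this case put $\beta(q)=|gh(q)|-|hg(q)|$. Since $\beta(z)=0$, we have
$|\beta(q)|\le K^2|z|$ for $z$-periodic $q$. Write $\kappa(\#)=\#v$. Then
$w_N=\#v\kappa(v)\cdots\kappa^{N-1}(v)$ consists of $\#$ and $N|v|$ words which
are $z$-periodic. As $|v|<K^2$, we get
\begin{equation}\label{Delta}
|\beta(q)|\le\Delta:=NK^4|z|\qquad\mbox{for all } q\preceq w_N.
\end{equation}
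By (b), $m(\kappa^s)\ge m(f)\ge|z|$. So by (\ref{sizes}) we have
$m(\kappa^{j_0})\ge10\Delta$ for $j_0=s+\lceil\log(10NK^4)\rceil$. Put
$j_1=j_0+n^2+n$. Since $n\le\log K$, we have $2(j_1+1)\le S$ if $C_0$ is large
enough.

Let $v'$ be the first letter of $\kappa(v)$. For each factor $a'b'$ of length
two of $vv'$, let $a$ be the last letter of $\kappa^n(a')$ and let $b$ be the
first letter of $\kappa^n(b')$. These letters lie on cycles of the maps which
send a letter to the last, respectively first, letter of its image under
$\kappa$. So we can choose $j$ with $j_0<j\le j_0+n^2$ such that $\kappa^j(a)$
ends with $a$ and $\kappa^j(b)$ begins with $b$.

Suppose that $\kappa^j(ab)$ is not $z$-periodic for one of these pairs. Take
$\phi=\kappa^j$, $\psi=hg\kappa^{j-1}$ and $\alpha$ empty. Let $q_0$ be a word
ending with $a$ such that $q_0b\preceq w_{n+2}$. For $i\le B$ the word $q_i$
ends with $a$, and $\phi(q_ib)$ and $\psi(q_ib)$ are prefixes of $w_N$. On all
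prefixes of $q_ib$ the lengths of the images under $\phi$ and $\psi$ differ by
at most $\Delta$, by (\ref{Delta}). Assume that $|\phi(q_i)|-|\psi(q_i)|$ is
not constant. Lemma \ref{overlap}, applied to the word $ab$, shows that
$\phi(ab)$ has a period at most $2\Delta$ after deleting at most $3\Delta$
letters at each end. The remaining word shares at least $7\Delta$ letters with
each of the $z$-periodic words $\phi(a)$ and $\phi(b)$. By Lemma \ref{per},
$\phi(ab)$ is $z$-periodic, a contradiction. So the difference is a constant
$c$, and $|c|\le\Delta<m(\kappa^{j-1})$ gives the required inequality.

Suppose finally that all the words $\kappa^j(ab)$ are $z$-periodic. By Lemma
\ref{per}(i), so are all $\kappa^i(a'b')$ with $i\ge j_1$, and hence all
prefixes of $\kappa^{j_1}(v)\kappa^{j_1+1}(v)\cdots$. Take
$\phi=gh\kappa^{j_1}$, $\psi=hg\kappa^{j_1}$, $q_0=\#$, the first letter $b$ of
$v$, and any prefix $\alpha b$ of $\phi(b)$. Write
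$\kappa^{j_1}(q_i)=w_{j_1}y_i$. The word $y_i\kappa^{j_1}(b)$ is $z$-periodic,
and it begins and ends with $\kappa^{j_1}(b)$. Hence $|z|$ divides $|y_i|$, and
$\beta(y_i)=0$. The difference of lengths is therefore always
$c=\beta(w_{j_1})$, and $|c|\le\Delta<m(\kappa^{j_1})$.
\end{proof}

\section{The equality problem for arbitrary morphisms}
Let again $g,h:X^*\longrightarrow X^*$ be any morphisms such that $g^\omega(x)$
and $h^\omega(x)$ exist. We first show that a balance property as in Lemma
\ref{bal} is enough, even if only some of the letters are counted.

\begin{lemma}\label{mark}
Let $\phi,\psi$ be distinct products of length $s$, let $Z\subseteq X$, and let
$b$ be a letter. Let $\alpha b\preceq\phi(b)$ and $q_0b\preceq w_t$, with $q_0$
nonempty, and put $q_{i+1}=\phi(q_i)\alpha$. Assume that
$$|\phi(q_i)|_Z-|\psi(q_i)|_Z=c\qquad(0\le i\le B),$$
where $|c|<\min(|\phi(b)|_Z,|\psi(b)|_Z)$. If $w_{t+(B+1)s}\preceq w$, then
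$g^\omega(x)=h^\omega(x)$.
\end{lemma}
\begin{proof}
Write $\phi=e\phi_0$ and $\psi=e\psi_0$, where the products $\phi_0$ and
$\psi_0$ begin with different factors. For $i\le B$ the words $\phi_0(q_ib)$
and $\psi_0(q_ib)$ are prefixes of $w$, by Lemma \ref{prod}(iii).

Give a word $y$ the weight $|e(y)|_Z$. Let $\alpha_1$ be the longest prefix of
$\phi_0(b)$ of weight at most $\max(-c,0)$, and let $\alpha_2$ be the longest
prefix of $\psi_0(b)$ of weight at most $\max(c,0)$. Both are proper prefixes.
Hence $\phi_0(q_i)\alpha_1$ and $\psi_0(q_i)\alpha_2$ are both the longest
prefix of $w$ of weight at most $\max(|\phi(q_i)|_Z,|\psi(q_i)|_Z)$. So
\begin{equation}\label{align}
\phi_0(q_i)\alpha_1=\psi_0(q_i)\alpha_2
\end{equation}
for $i\le B$.

Add a new letter $\$$. Define endomorphisms $\phi',\psi'$ of the free group on
$X\cup\{\$\}$ which act on $X$ as $\phi_0e$ and $\psi_0e$, and satisfy
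$$\phi'(\$)=\phi_0\bigl(e(\alpha_1)^{-1}\alpha\bigr)\alpha_1\$,\qquad
\psi'(\$)=\psi_0\bigl(e(\alpha_1)^{-1}\alpha\bigr)\alpha_2\$.$$
For $y_i=\phi_0(q_i)\alpha_1\$$ we have $\phi'(y_i)=y_{i+1}$ and
$\psi'(y_i)=\psi_0(q_{i+1})\alpha_2\$$. These words contain no inverses, so
Lemma \ref{fox} extends (\ref{align}) to all $i$. If $w$ were finite, we would
have $w\preceq\phi^i(x)\preceq q_i$ for large $i$. The two sides of
(\ref{align}) would then differ in the letter after $w$, by Lemma
\ref{prod}(ii).
\end{proof}

The next lemma provides the letters to be counted.

\begin{lemma}\label{top}
Assume that $w$ is finite and $w_{4n^4}\preceq w$. Then there are distinct
products $f_1,f_2$ of equal length at most $2n^4$, a nonempty prefix $p$ of
$w_{2n^4}$, and nonempty sets $Z\subseteq U\subseteq X$ such that
$w\in pU^*$ and, for $i=1,2$,
\begin{enumerate}
\item[(i)] $f_i(p)=pv_i$, where $v_i\in U^*$ contains a letter of $Z$;
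\item[(ii)] $f_i(U)\subseteq U^*$;
\item[(iii)] $f_i(a)$ contains all letters of $Z$ if $a\in Z$, and none if
$a\in U-Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The graph of a morphism has an edge from $a$ to $b$ if $b$ occurs in the image
of $a$. There are $2^{n^2}$ graphs on $X$, so two distinct products $e_1,e_2$
of length $n^2+1$ have the same graph. Write $e_1(x)=xv$, and let $U_j$ be the
set of letters occurring in the words $e_1^i(v)$ with $i\ge j$. These sets
decrease, and $U_{j+1}$ is the set of successors of $U_j$. Hence
$U:=U_n=U_{n+1}$. Put $p=e_1^n(x)$. Lemma \ref{prod} shows that
$p\preceq w_{2n^4}$, that $U$ is nonempty and that $w\in pU^*$.

Every vertex of $U$ has a predecessor in $U$. So $U$ has a strongly connected
component which contains a cycle and is entered by no edge from the rest of
$U$. Let $\pi$ be its period and let $Z$ be its smallest cyclic class. Then
$k=\pi|Z|^2\le n^2$. By Wielandt's bound for primitive matrices, any two
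vertices of $Z$ are joined by a path of length $k$. No path of this length
leads from $U-Z$ to $Z$. Thus $f_i=e_i^k$ satisfies (ii) and (iii).

We have $f_i(p)\preceq w$, so $f_i(p)=pv_i$ with $v_i\in U^*$. If $v_i$ had no
letter of $Z$, then no word $f_i^j(p)=pv_if_i(v_i)\cdots f_i^{j-1}(v_i)$ would
have one after $p$. For $i=1$ this contradicts the definition of $U$. For $i=2$
it is then impossible too, since $pv_1\preceq w\preceq f_2^j(p)$ for large $j$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $X$ have $n$
letters and let $g,h:X^*\longrightarrow X^*$ be morphisms such that
$g^\omega(x)$ and $h^\omega(x)$ exist. Put $M=\max(M_g,M_h)$ and
$A=\lceil Cn^{10}\log M\rceil$. Then $g^\omega(x)=h^\omega(x)$ if and only if
$$(gh)^A(x)\in\COMP(g,h).$$
\end{theorem}
\begin{proof}
If the infinite words are equal, then $g(w_A)$ and $h(w_A)$ are prefixes of
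$w$. Conversely, assume that $w_A\in\COMP(g,h)$ and that $w$ is finite. By
Lemma \ref{prod}(i) and (ii), $w_A\preceq w$. Put $K=M^{4n^4}$, and let $S$ and
$N$ be as in Section 5. Then $S=O(n^5\log M)$ and $N=O(n^6\log M)$. Choose $C$
so that
$$A\ge 2n^4+4n^4N.$$

Take $f_1,f_2,p,U,Z$ from Lemma \ref{top}. Let $\zeta:U^*\longrightarrow Z^*$
erase the letters outside $Z$, and for $q=py\in pU^*$ put $\bar q=\#\zeta(y)$.
Define morphisms $\bar f_1,\bar f_2$ by
$$\bar f_i(\#)=\#\zeta(v_i),\qquad \bar f_i(a)=\zeta(f_i(a))\quad(a\in Z).$$
They satisfy (a)--(c), and $\overline{f_i(q)}=\bar f_i(\bar q)$ for
$q\in pU^*$. Since $w\preceq f_i^j(p)$ for large $j$, the word $\bar w$ is a
common prefix of $\bar f_1^{\,\omega}(\#)$ and $\bar f_2^{\,\omega}(\#)$. Also
$(f_1f_2)^N(p)\preceq w_A\preceq w$, so
$(\bar f_1\bar f_2)^N(\#)\preceq\bar w$. Hence Lemma \ref{bal} applies to
$\bar f_1$ and $\bar f_2$.

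Replace $\bar f_i$ by $f_i$ in the two products given by that lemma. We get
distinct products $\phi,\psi$ of $g$ and $h$, of equal length $s\le2n^4S$. The
two occurrences of $b$ chosen in Lemma \ref{bal} lift to prefixes
$\alpha b\preceq\phi(b)$ and $q_0b\preceq(f_1f_2)^S(p)\preceq w_t$, where
$t=2n^4+4n^4S$ and $q_0\in pU^*$. If $q_{i+1}=\phi(q_i)\alpha$, then the words
$\bar q_i$ are those of Lemma \ref{bal}. So $|\phi(q_i)|_Z-|\psi(q_i)|_Z=c$ for
$i\le B$, and $|c|<\min(|\phi(b)|_Z,|\psi(b)|_Z)$. Finally $t+(B+1)s\le A$.
Lemma \ref{mark} now shows that $w$ is infinite, a contradiction.
\end{proof}

\begin{corollary}
The equality problem for pure morphic words and the D0L sequence equivalence
problem are decidable in polynomial time, the alphabet being part of the input.
\end{corollary}
\begin{proof}
The words in Theorems \ref{seq} and \ref{main} are generated by straight-line
programs of polynomial size. From such a program one computes in polynomial
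time the length of the word and a program for any given prefix. Equality of
words given by straight-line programs is decidable in polynomial time \cite{P}.
\end{proof}

For recurrent words Theorem \ref{rec} gives a much shorter test, consisting of
$O(n)$ comparisons of compressed words. It remains open whether $A$ in Theorem
\ref{main} can be taken to be $O(n)$, or even independent of $M$.

\end{document}
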